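\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sm}{\mathbf{Sm}/k}
\newcommand{\Noe}{\mathbf{Noeth}/k}
\newcommand{\ol}{\overline}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Moving cohomology classes with supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Chow's moving lemma for classes with supports on every smooth quasi-projective variety, in any cohomology theory satisfying the axioms of the Bloch--Ogus--Gabber theorem. Schreieder had proved this for varieties with a smooth projective compactification and theories with an action of algebraic cycles. For theories commuting with limits, we extend the result to every regular noetherian scheme that contains a field and carries an ample line bundle. In particular, Chow's moving lemma for cycles holds on all such schemes.
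\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$. For a presheaf of spectra $E$ on a category of $k$-schemes and a closed subset $Z\subset X$, write $E^Z(X)$ for the homotopy fiber of $E(X)\to E(X\setminus Z)$, and $E^Z_m(X)$ for its $m$th homotopy group. We call $E$ a \emph{cohomology theory} if it satisfies Nisnevich excision, a condition on $\PP^1$ that is weaker than homotopy invariance, and, when $k$ is finite, a weak form of transfers (see Section \ref{sec theories}). These are essentially the axioms under which Colliot-Th\'el\`ene, Hoobler and Kahn prove the Gersten conjecture \cite{CTHK}. They hold for \'etale cohomology, algebraic $K$-theory, Hodge cohomology, and every theory represented by a motivic $\PP^1$-spectrum.

Suppose $Z$ has codimension $\geq c$ in a regular scheme $X$, and let $S\subset X$ be a subvariety. To \emph{move} a class $\alpha\in E^Z_m(X)$ is to find a class $\alpha'\in E^{Z'}_m(X)$ with the same image in $E^W_m(X)$, where $Z'$ has codimension $\geq c$ and $W\supset Z\cup Z'$ has codimension $\geq c-1$. The moving problem asks whether $Z'$ can be made to meet $S$ properly. Two classical theorems are instances of it. For cycle classes it is Chow's moving lemma \cite{Chow, Roberts}. For finite $S$ it is the effacement theorem of Quillen, Bloch--Ogus and Gabber \cite{Quillen, BO, Gabber}.

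Schreieder \cite{Sch} solved the problem for arbitrary $S$ under two hypotheses: $X$ has a smooth projective compactification, and algebraic cycles act on $E$. His proof moves the diagonal of the compactification and uses both. This leaves open the general smooth quasi-projective variety in positive characteristic, theories such as $K$-theory and Milnor--Witt cohomology in any characteristic, and schemes that are not of finite type. We settle all three cases for schemes containing a field.

Say that a subset $B$ of a noetherian scheme $T$ has \emph{codimension $\geq c$} if $\dim\OO_{T,t}\geq c$ for all $t\in B$. In place of $S$ we allow any morphism $g:T\to X$ with $T$ noetherian. A disjoint union of subvarieties is the basic example.

\begin{theorem}[see Section \ref{sec iterate}]\label{main smooth}
Let $X$ be a smooth quasi-projective scheme over a field $k$, let $Z\subset X$ be closed of codimension $\geq c\geq1$, and let $g:T\to X$ be a morphism with $T$ noetherian. There are closed subsets $Z',W\subset X$, with $Z\cup Z'\subset W$, such that:
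\begin{enumerate}
\item $Z'$ and $g^{-1}(Z')$ have codimension $\geq c$;
\item $W$ and $g^{-1}(W\setminus Z)$ have codimension $\geq c-1$;
\item for every cohomology theory $E$, the image of $E^Z_*(X)$ in $E^W_*(X)$ is contained in the image of $E^{Z'}_*(X)$.
\end{enumerate}
\end{theorem}

The second theorem makes no finite type assumption, and the supports may then depend on the class. It also allows singularities, at which no improvement is claimed.

\begin{theorem}[see Section \ref{sec noeth proof}]\label{main noeth}
Let $k$ be a perfect field and $E$ a continuous cohomology theory (Definition \ref{def theory}). Let $X$ be a reduced noetherian $k$-scheme with an ample line bundle, let $Z\subset X$ be closed of codimension $\geq c\geq 1$, and let $g:T\to X$ be a morphism with $T$ noetherian. Let $\Sigma$ be the set of points of $Z$ at which $X$ is not regular. For every $\alpha\in E^Z_m(X)$ there are closed subsets $Z',W\subset X$, with $Z\cup Z'\subset W$, and a class $\alpha'\in E^{Z'}_m(X)$ such that:
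\begin{enumerate}
\item $Z'$ and $g^{-1}(Z'\setminus\Sigma)$ have codimension $\geq c$;
\item $W$ and $g^{-1}(W\setminus Z)$ have codimension $\geq c-1$;
\item $\alpha$ and $\alpha'$ have the same image in $E^W_m(X)$.
\end{enumerate}
\end{theorem}

Several particular cases are of independent interest. For $K$-theory, Theorem \ref{main noeth} gives Chow's moving lemma, with integer coefficients, on every regular noetherian scheme that contains a field and has an ample line bundle (Corollary \ref{chow}). This includes the spectrum of any regular ring containing a field. We know of no earlier proof in this generality; for one-dimensional cycles on arithmetic schemes see \cite{GLL}. For semilocal $X$, the theorem extends Panin's equicharacteristic Gersten theorem \cite{Panin} from $K$-theory to all continuous theories (Corollary \ref{gersten}). Theorem \ref{main smooth} gives a moving lemma for Rost--Schmid complexes, and so for Chow--Witt groups (Corollary \ref{RS}). It also extends the effacement, purity and finite level Gersten theorems of \cite{Sch} to all characteristics (Corollaries \ref{efface} and \ref{finite level}).

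The method is the one that Ross \cite[\S3.3]{Ross}, following Levine \cite{Levine}, uses to compare support conditions on $\Delta^\bullet\times X\times\A^q$ for affine or projective $X$. A general theory has no pushforward along a finite projection $f$. Excision provides a substitute, but only away from the exceptional locus of $f|_Z$. The idea is to arrange the support conditions in a tower and to absorb the exceptional locus, together with the residual part of $f^{-1}f(Z)$, into the next level. One then has only to prove that a map to a cofiber vanishes. Bachmann and Yakerson \cite{BY} have applied Levine's form of this argument to Rost--Schmid complexes. Our dimension counts are the classical ones \cite{Roberts}, and the vanishing itself comes from Gabber's argument on the projective line \cite{Gabber, CTHK}.

Two further observations give the present results. First, with no simplicial direction, the boundary of $Z$ in a singular compactification can be absorbed along with the exceptional locus. Second, the general position conditions can be checked fiber by fiber over an arbitrary noetherian scheme. Consequently a move made on a variety can be chosen so that it stays in good position after a given nonflat pullback. Together with Popescu's theorem, which entered this subject through \cite{Panin}, this yields Theorem \ref{main noeth}. The method says nothing in mixed characteristic; see Remark \ref{limits}.

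\section{Supports and cohomology theories}

\subsection{A tower of support conditions}\label{sec tower}

For a point $t$ of a noetherian scheme $T$ put $\delta(t)=\dim\OO_{T,t}$. Let $X$, $Z$, $c$, $\Sigma$ and $g:T\to X$ be as in either main theorem, so that $\Sigma=\emptyset$ in the smooth case. Replacing $T$ by $T\sqcup X$, we assume that the identity of $X$ is part of $g$. The assertions about codimension in $X$ then follow from those about codimension in $T$.

For $0\leq j\leq c$, let $\mathcal S_j$ be the collection of closed subsets $A\subset X$ such that, for all $t\in g^{-1}(A)$,
\[
\delta(t)<c\ \Longrightarrow\ g(t)\in Z,\qquad\qquad \delta(t)<j\ \Longrightarrow\ g(t)\in\Sigma .
\]
We obtain a tower
\begin{equation}\label{tower}
\mathcal S_c\subset\mathcal S_{c-1}\subset\cdots\subset\mathcal S_0,\qquad Z\in\mathcal S_0 .
\end{equation}
Every member of $\mathcal S_0$ has codimension $\geq c$ in $X$. If $A\in\mathcal S_c$, then $g^{-1}(A\setminus\Sigma)$ has codimension $\geq c$.

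For a closed subset $A$, let $P(A)$ be the finite set of regular points of $X$ that are images of generic points of $g^{-1}(A)$.

\begin{definition}
An \emph{improvement} of $A$ is a pair $(A',W)$ of closed subsets of $X$, with $A\cup A'\subset W$, such that $g^{-1}(A'\setminus A)$ has codimension $\geq c$, $g^{-1}(W\setminus A)$ has codimension $\geq c-1$, and $A'\cap P(A)=\emptyset$.
\end{definition}

\begin{lemma}\label{descend}
Let $A\in\mathcal S_j$ with $j<c$, and let $(A',W)$ be an improvement of $A$. Then $A'\in\mathcal S_{j+1}$, and $g^{-1}(W\setminus Z)$ has codimension $\geq c-1$.
\end{lemma}

\begin{proof}
Let $t\in g^{-1}(A')$ with $\delta(t)<c$. Then $g(t)\in A$, and so $g(t)\in Z$. Suppose that $\delta(t)\leq j$ and that $g(t)$ is regular. A proper generization $t'$ of $t$ in $g^{-1}(A)$ would have $\delta(t')<j$ and regular image, contrary to $A\in\mathcal S_j$. Hence $t$ is a generic point of $g^{-1}(A)$, so $g(t)\in A'\cap P(A)$, a contradiction. Finally, if $g(t)\in W$ and $\delta(t)<c-1$, then $g(t)\in A$, and so $g(t)\in Z$.
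\end{proof}

The next lemma replaces the usual appeal to a general member of a family. Since $T$ is not of finite type, we do not claim that the good parameters form an open set.

\begin{lemma}\label{specialize}
Let $\tilde k$ be an infinite field that is separable algebraic over $k$, and let $\Omega\subset\A^r_k$ be a nonempty open subset. Suppose given finitely many noetherian $k$-schemes $T_i$ and constructible subsets $B_i\subset T_i\times\A^r$, such that each fiber of $B_i$ over $T_i$ has codimension $\geq c_i$ in the corresponding affine space. Then there are a finite extension $k'\subset\tilde k$ of $k$ and a point $a\in\Omega(k')$ such that, for every $i$, the fiber $(B_i)_a$ has codimension $\geq c_i$ in $(T_i)_{k'}$.
\end{lemma}

If $k$ is infinite we take $\tilde k=k$. If $T_i$ is a point and $c_i\geq1$, the conclusion says that $(B_i)_a$ is empty.

\begin{proof}
By the dimension formula for flat morphisms, $B_i$ has codimension $\geq c_i$ in $T_i\times\A^r$. So does its closure, because a constructible set contains the generic points of its closure. We prove the conclusion for closed $B_i$ of codimension $\geq c_i$, by induction on $r$.

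The last coordinate $x_r$ sends the generic points of the $B_i$ to finitely many points of $\A^1_k$. Choose $\lambda\in\tilde k$, with minimal polynomial $\mu$, whose image in $\A^1_k$ is none of these and such that the hypersurface $\mu(x_r)=0$ meets $\Omega$. A point of $B_i$ on this hypersurface is not generic in $B_i$, so its local ring in $T_i\times\A^r$ has dimension $\geq c_i+1$. The quotient of that ring by $\mu(x_r)$ has dimension $\geq c_i$. The hypersurface is an affine $(r-1)$-space over $(T_i)_{k(\lambda)}$, and the induction hypothesis applies over $k(\lambda)$.
\end{proof}

\subsection{The axioms}\label{sec theories}

Let $\Sm$ denote the category of smooth separated $k$-schemes of finite type, and $\Noe$ the category of separated noetherian $k$-schemes. For $U\subset X$ open, we abbreviate $E^{Z\cap U}(U)$ to $E^Z(U)$. Closed subsets $Z'\subset W\subset X$ give a long exact sequence
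\begin{equation}\label{triple}
\cdots\to E^{Z'}_m(X)\to E^W_m(X)\to E^W_m(X\setminus Z')\to E^{Z'}_{m-1}(X)\to\cdots .
\end{equation}

\begin{definition}\label{def theory}
A \emph{cohomology theory} is a presheaf of spectra $E$ on $\Sm$ or on $\Noe$ with the following properties.
\begin{enumerate}
\item[(E1)] If $f:X'\to X$ is \'etale and induces an isomorphism $f^{-1}(Z)\to Z$ of reduced closed subschemes, then $E^Z(X)\to E^{f^{-1}(Z)}(X')$ is a weak equivalence.
\item[(E2)] Let $V\in\Sm$ and let $F\subset V$ be closed. A class in $E^{\PP^1_F}_m(\PP^1_V)$ whose restriction to the section at infinity is zero restricts to zero in $E^{\A^1_F}_m(\A^1_V)$.
\item[(E3)] If $k$ is finite and $k'/k$ has odd degree $d$, then each element of the kernel of $E^Z_m(X)\to E^{Z_{k'}}_m(X_{k'})$ is killed by a power of $d$.
\end{enumerate}
The theory is \emph{continuous} if it is defined on $\Noe$, and $E(\lim X_\lambda)$ is the homotopy colimit of the $E(X_\lambda)$ for every cofiltered system with affine transition maps and noetherian limit.
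\end{definition}

\begin{example}
Homotopy invariance on $\Sm$ implies (E2). Indeed, the restrictions to $\infty$ and to $1$ agree, as one sees on $\PP^1\setminus 0$, and restriction from $\A^1_V$ to $1$ is injective. A projective bundle formula also implies (E2), because $\OO(1)$ is trivial on $\A^1$ and at $\infty$. This covers Hodge and logarithmic Hodge--Witt cohomology; see \cite[\S7]{CTHK} for more examples. Axiom (E3) is empty for infinite $k$. It holds whenever there are trace maps for constant field extensions, and for theories represented by $\PP^1$-spectra \cite[Cor.~9.4.2]{Levine}. Nonconnective $K$-theory is a continuous theory \cite{TT}, as is \'etale cohomology with coefficients $\mathbb Z/n$ for $n$ invertible in $k$.
\end{example}

Axiom (E2) is used only through the following lemma of Gabber.

\begin{lemma}\label{gabber}
Let $V\in\Sm$, let $F\subset V$ be closed, and let $Y\subset\A^1_F$ be closed and finite over $V$. Then $E^Y_*(\A^1_V)\to E^{\A^1_F}_*(\A^1_V)$ is zero.
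\end{lemma}

\begin{proof}
The set $Y$ is closed in $\PP^1_V$ and misses infinity. By (E1), any class extends to $E^Y_*(\PP^1_V)$. The image of the extension in $E^{\PP^1_F}_*(\PP^1_V)$ vanishes at infinity, and (E2) applies.
\end{proof}

\section{Moving supports on varieties}

\subsection{A single move}

The following proposition is the geometric core of the paper. It allows $T$ to map to the boundary of the compactification, which will be needed in Section \ref{sec noeth}.

\begin{proposition}\label{move}
Let $\ol N\subset\PP^M_k$ be a closed subscheme of pure dimension $n$, and let $N\subset\ol N$ be open. Let $1\leq c\leq n$, and let $Z\subset N$ be a closed subset of dimension $\leq n-c$, contained in the smooth locus of $N$, with closure $\ol Z\subset\ol N$. Let $P\subset Z$ be finite, and let $g:T\to\ol N$ be a morphism with $T$ noetherian. There are closed subsets $Z',W\subset\ol N$, with $\ol Z\cup Z'\subset W$, having the following properties.
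\begin{enumerate}
\item $g^{-1}(Z'\setminus\ol Z)$ has codimension $\geq c$, and $g^{-1}(W\setminus\ol Z)$ has codimension $\geq c-1$.
\item $Z'\cap P=\emptyset$.
\item The map $E^Z_*(N)\to E^W_*(N\setminus Z')$ is zero for every cohomology theory $E$ defined on $N$.
\item For every open $N_0\subset N$ there is an open $N_1\subset N_0$ such that $g^{-1}(N_0\setminus N_1)$ has codimension $\geq c-1$ and $E^Z_*(N_0)\to E^W_*(N_1\setminus Z')$ is zero for every such $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We add the generic points of $Z$ to $P$, and give $\ol Z$ its reduced structure. Until Step 5 we assume that $k$ is infinite.

\smallskip
\textit{Step 1. Choose a projection.}
Let $\Lambda$ be the affine space of linear maps $L:k^{M+1}\to k^{n+1}$. Those $L$ whose center misses $\ol N$ form a nonempty open subset, and each of them defines a finite morphism $\ol N\to\PP^n$.

Say that a geometric point $x$ of $\ol N$ is \emph{doubled} by $L$ if $Lx$ and $Lz$ are linearly dependent for some geometric point $z\neq x$ of $\ol Z$. By Chevalley's theorem this defines a constructible subset of $\ol N\times\Lambda$. For fixed $x\neq z$, the linear map $L\mapsto(Lx,Lz)$ onto the $(n+1)\times2$ matrices is surjective, and the matrices of rank $\leq1$ have codimension $n$. Since $\dim\ol Z\leq n-c$, the maps $L$ that double a given $x$ have codimension $\geq c$ in $\Lambda$.

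At a smooth point $x$, the projection is \'etale when $L$ is injective on the $(n+1)$-dimensional cone over the embedded tangent space. This is a nonempty open condition on $L$.

Apply Lemma \ref{specialize} to $T$ and to the points of $P$. We obtain a finite linear projection $f:\ol N\to\PP^n$ such that:
\begin{enumerate}
\item[(a)] the points $t\in T$ for which $g(t)$ is doubled have codimension $\geq c$;
\item[(b)] no point of $P$ is doubled, and $f$ is \'etale at each of them.
\end{enumerate}

\smallskip
\textit{Step 2. Isolate the exceptional locus.}
Put $\ol Y=f(\ol Z)$, and let $N^{\et}$ be the open subset of $N$ on which $f$ is \'etale. Define a closed subset of $\ol Y$ by
\[
D=\{y: \dim_{\kappa(y)}\OO(\ol Z_y)\geq2\}\ \cup\ f(\ol Z\setminus N^{\et}),
\]
and put $Z^\circ=\ol Z\setminus f^{-1}(D)$. Note that $D$ contains the image of the boundary $\ol Z\setminus Z$, and that $Z^\circ\subset Z\cap N^{\et}$.

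Over $\PP^n\setminus D$, the finite morphism $\ol Z\to\PP^n$ has fibers of length $\leq1$, so it is a closed immersion. Hence $Z^\circ\to\ol Y\setminus D$ is an isomorphism of reduced schemes. Thus $Z^\circ$ is a section of the \'etale morphism $N^{\et}\cap f^{-1}(\ol Y\setminus D)\to\ol Y\setminus D$, and it is open in $f^{-1}(\ol Y)$. The residual set
\[
Z^+=f^{-1}(\ol Y)\setminus Z^\circ
\]
is therefore closed in $\ol N$.

By (b), the geometric fiber of $\ol Z\to\PP^n$ through a point of $P$ is a single reduced point, and that point lies in $N^{\et}$. So $P\subset Z^\circ$. In particular $D$ is nowhere dense in $\ol Y$, and either $D=\emptyset$ or $\dim D\leq n-c-1$.

\smallskip
\textit{Step 3. Choose a cone.}
For a closed subset $A\subset\PP^n$ and a geometric point $y$, let $J(y,A)$ be the union of $\{y\}$ and the lines joining $y$ to the other points of $A$. It is constructible, of dimension $\leq\dim A+1$, and it is a point if $A$ is empty.

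We shall choose a flag $v\in H\subset\PP^n$, consisting of a point and a hyperplane, with $v\notin\ol Y$. For fixed $y$, consider the following conditions on the flag:
\begin{enumerate}
\item[(i)] $v\in J(y,\ol Y)$;
\item[(ii)] $v\in J(y,\ol Y)$ and $y\in H$;
\item[(iii)] $v\in J(y,D)$.
\end{enumerate}
They define subsets of the flag variety of codimension at least $c-1$, $c$ and $c$, respectively. For (ii), observe that $v=y$ has codimension $n\geq c$, while for $v\neq y$ the requirement $y\in H$ is one further condition. All three are constructible conditions on $(y,v,H)$.

The flag variety is a quotient of $GL_{n+1}$, which is open in an affine space. So Lemma \ref{specialize} provides a $k$-rational flag, with $v\notin\ol Y$, such that:
\begin{enumerate}
\item[(c)] the sets of $t\in T$ for which $y=f(g(t))$ satisfies (i), (ii), (iii) have codimension at least $c-1$, $c$, $c$, respectively;
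\item[(d)] for $x\in P$, the point $f(x)$ does not lie on $H$ and does not satisfy (iii).
\end{enumerate}
For closed $A\subset\ol Y$, the cone $K(A)=J(v,A)$ is closed, and
\begin{equation}\label{swap}
y\in K(A)\setminus A\quad\Longrightarrow\quad v\in J(y,A).
\end{equation}
Define
\[
W=f^{-1}\bigl(K(\ol Y)\bigr),\qquad Z'=Z^+\ \cup\ f^{-1}\bigl(K(D)\bigr)\ \cup\ f^{-1}\bigl(K(\ol Y)\cap H\bigr).
\]

We verify (1). Suppose $x=g(t)$ lies in $W\setminus\ol Z$, and put $y=f(x)$. If $y\in\ol Y$, then $x$ is doubled, and $\delta(t)\geq c$ by (a). If $y\notin\ol Y$, then (i) holds by \eqref{swap}, so $\delta(t)\geq c-1$. If in this second case $x\in Z'$, then $x\notin Z^+$, so (ii) or (iii) holds and $\delta(t)\geq c$.

We verify (2). A point $x\in P$ lies in $Z^\circ$, so $x\notin Z^+$ and $f(x)\notin D$. By (d) and \eqref{swap}, $f(x)$ lies neither in $K(D)$ nor in $H$.

\smallskip
\textit{Step 4. Apply excision.}
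Let $N_0\subset N$ be open. Let $A\subset\ol Z$ be the closure of $Z\setminus N_0$, and put
\[
N_1=N_0\setminus f^{-1}\bigl(K(f(A))\bigr).
\]
Suppose $x=g(t)$ lies in $N_0\setminus N_1$. Then $x\notin A$. So either $f(x)\in f(A)$ and $x$ is doubled, or (i) holds by \eqref{swap}. In both cases $\delta(t)\geq c-1$, which is the first assertion of (4). If $N_0=N$, then $A=\emptyset$ and $N_1\setminus Z'=N\setminus Z'$. Thus (3) is a special case of the vanishing in (4), which we now prove.

Let $\pi:\PP^n\setminus v\to\PP^{n-1}$ be the projection from $v$. It is finite on $\ol Y$, and it identifies $\PP^n\setminus H$ with the affine line over $\A^{n-1}\subset\PP^{n-1}$. Set
\begin{gather*}
V=\A^{n-1}\setminus\pi\bigl(D\cup f(A)\bigr),\qquad F=V\cap\pi(\ol Y),\qquad Y=\ol Y\cap\A^1_V,\\
U=\bigl(N_0\cap f^{-1}(\A^1_V)\bigr)\setminus Z^+ .
\end{gather*}
Then $Y\subset\A^1_F$ is finite over $V$. From the definitions, $U$ is an open subset of $N_1\setminus Z'$, and
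\[
U\cap f^{-1}(\A^1_F)=U\cap W=(N_1\setminus Z')\cap W .
\]
Since $Z^+$ has been removed from $U$, and $Y$ misses $D\cup f(A)$, we also have
\[
U\cap f^{-1}(Y)=U\cap Z=Z^\circ\cap f^{-1}(Y).
\]
By Step 2, this last set maps isomorphically onto $Y$, and $f$ is \'etale in a neighborhood of it. Axiom (E1) therefore gives the two isomorphisms in the commutative diagram
\[
\xymatrix{
E^Z_*(N_0)\ar[r]\ar[d] & E^Z_*(U)\ar[d] & E^Y_*(\A^1_V)\ar[l]_-{f^*}^-{\cong}\ar[d]\\
E^W_*(N_1\setminus Z')\ar[r]^-{\cong} & E^W_*(U) & E^{\A^1_F}_*(\A^1_V).\ar[l]_-{f^*}
}
\]
The right vertical arrow is zero by Lemma \ref{gabber}. Hence the middle one is zero, and so is the left one.

\smallskip
\textit{Step 5. Finite fields.}
Let $k$ be finite and let $\ell\in\{3,5\}$. In Steps 1 and 3, use Lemma \ref{specialize} with $\tilde k$ the maximal pro-$\ell$ extension of $k$. Steps 1--4 use only (E1) and (E2). They produce a finite extension $k_\ell$ of $\ell$-power degree and subsets $Z'_\ell,W_\ell\subset\ol N_{k_\ell}$ satisfying (1)--(4) for the base change of the data to $k_\ell$.

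Let $Z'$ and $W$ be the unions, over the two values of $\ell$, of the images of $Z'_\ell$ and $W_\ell$ in $\ol N$. In (4), remove from $N_0$ the images of both closed sets that were removed over the fields $k_\ell$. The morphism $T_{k_\ell}\to T$ is finite \'etale and preserves $\delta$, so the assertions about codimension descend. So does (2).

Finally, consider a class in the image of the map in (3) or (4). It vanishes after base change to $k_3$ and after base change to $k_5$. By (E3) it is killed by a power of $3$ and by a power of $5$, so it is zero.
\end{proof}

\subsection{Descending the tower}\label{sec iterate}

\begin{proof}[Proof of Theorem \ref{main smooth}]
We may assume that $X$ is connected of dimension $n\geq c$, and we adopt the conventions of Section \ref{sec tower}. Let $\ol N$ be the closure of $N=X$ in a projective embedding, and put $Z_0=Z$.

Suppose $Z_j\in\mathcal S_j$ has been constructed, with $j<c$. Apply Proposition \ref{move} to $Z_j$ and $P(Z_j)$, and intersect the resulting sets with $X$. This gives an improvement $(Z_{j+1},W_{j+1})$ of $Z_j$ such that
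\[
E^{Z_j}_*(X)\to E^{W_{j+1}}_*(X\setminus Z_{j+1})
\]
is zero for all $E$. By Lemma \ref{descend}, $Z_{j+1}\in\mathcal S_{j+1}$. By \eqref{triple}, every class supported on $Z_j$ has the same image in $E^{W_{j+1}}_*(X)$ as some class supported on $Z_{j+1}$.

Take $Z'=Z_c$ and $W=W_1\cup\dots\cup W_c$. Then (3) is clear, and (1) and (2) follow from Lemma \ref{descend}.
\end{proof}

\begin{remark}
For infinite $k$ the theorem has a universal form. Apply it to the theory represented by $X/(X\setminus Z)$ in the motivic homotopy category of $S^1$-spectra, and to the identity class. It says that the quotient map $X/(X\setminus W)\to X/(X\setminus Z)$ factors in that category through the quotient map to $X/(X\setminus Z')$.
\end{remark}

\section{Moving supports on noetherian schemes}\label{sec noeth}

In this section $k$ is perfect and $E$ is continuous. We use Popescu's theorem in the following form: a regular noetherian algebra over a perfect field $k$ is a filtered colimit of smooth $k$-algebras \cite{Popescu}. It is applied only to semilocal rings. The ample line bundle then extends the resulting smooth model to a singular projective one, which is all that Proposition \ref{move} requires.

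\subsection{Projective models}

We first recall, with its proof, a standard consequence of reduction to the diagonal.

\begin{lemma}\label{height}
Let $N\in\Sm$, let $C\subset N$ be an irreducible closed subset of codimension $e$, and let $u:X\to N$ be a morphism with $X$ noetherian. Then $\delta(x)\leq e$ for every generic point $x$ of $u^{-1}(C)$.
\end{lemma}

\begin{proof}
We may assume that $X=\Spec\OO_{X,x}$ and that $N$ is connected of dimension $n$. The graph of $u$ is locally cut out in $X\times N$ by $n$ equations, and it meets $X\times C$ in a single point $\xi$. Hence $\dim\OO_{X\times C,\xi}\leq n$. Now $X\times C$ is flat over $X$, and $\xi$ is a closed point of the fiber $C_{\kappa(x)}$, which has pure dimension $n-e$. So $\delta(x)+n-e\leq n$.
\end{proof}

\begin{lemma}\label{model}
Let $X$ be a reduced noetherian $k$-scheme with an ample line bundle $\mathcal L$. Let $Z\subset X$ be closed of codimension $\geq c\geq1$, let $P\subset Z$ be a finite set of regular points of $X$, and let $\alpha\in E^Z_m(X)$. There exist $Z_N\subset N\subset\ol N$ as in Proposition \ref{move}, a class $\beta\in E^{Z_N}_m(N)$, a morphism $u:X\to\ol N$, and a closed subset $Z_\infty\subset Z\setminus P$ such that:
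\begin{enumerate}
\item $u^{-1}(\ol Z_N)\subset Z$ and $u^{-1}(Z_N)=Z\setminus Z_\infty$;
\item $u$ maps $X\setminus Z_\infty$ into $N$, and $u^*\beta=\alpha$ on $X\setminus Z_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1. A smooth model near $P$.}
Let $P^+$ be the union of $P$ and the generic points of $X$. The affine open sets $X_h\supset P^+$, for sections $h$ of positive powers of $\mathcal L$, are cofinal among the neighborhoods of $P^+$ \cite[4.5.4]{EGA2}. They are dense in $X$. Their limit is the spectrum of a regular semilocal ring $R$.

Fix one of them, $X_{h_0}$. After replacing $h_0$ by a power, choose sections $\tau_1,\dots,\tau_s$ of the same power of $\mathcal L$ as $h_0$, with no common zero, such that an initial segment $\tau_1,\dots,\tau_{s'}$ has common zero locus $Z$. By Popescu's theorem and continuity, we can find:
\begin{itemize}
\item a smooth $k$-algebra $B$ and a homomorphism $B\to R$;
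\item elements $b_j\in B$ mapping to $\tau_j/h_0$;
\item a class $\beta_B\in E^{Z_B}_m(\Spec B)$, where $Z_B=V(b_1,\dots,b_{s'})$, pulling back to the restriction of $\alpha$ to $\Spec R$.
\end{itemize}

By Lemma \ref{height}, the components of $Z_B$ of codimension $<c$ miss the image of $\Spec R$. As $R$ is semilocal, prime avoidance gives an element of $B$ that vanishes on these components and is a unit in $R$. Inverting it, we may assume that $Z_B$ has codimension $\geq c$. Next, multiply the connected components of $\Spec B$ by suitable affine spaces, pulling back the $b_j$ and $\beta_B$ and mapping $\Spec R$ to the zero sections. In this way we may assume that $\Spec B$ has pure dimension $\geq c$.

By continuity again, the map $\Spec R\to\Spec B$ extends to a morphism $w:X_h\to\Spec B$, for some affine $X_h$ with $P^+\subset X_h\subset X_{h_0}$, such that $w^*b_j=\tau_j/h_0$ and $w^*\beta_B=\alpha|_{X_h}$.

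\smallskip
\textit{Step 2. Compactify.}
Choose a closed embedding $\Spec B\subset\A^a$. After replacing $h$ by a power, the coordinates of $w$ have the form $\sigma_1/h,\dots,\sigma_a/h$ for global sections $\sigma_i$. We may also choose sections $\rho_1,\dots,\rho_{a'}$, of the same degree as $h$, with no common zero. Define
\[
u=\bigl([h_0:\tau_1:\dots:\tau_s],\ [h:\sigma_1:\dots:\sigma_a:\rho_1:\dots:\rho_{a'}]\bigr):X\to\PP^s\times\PP^{a+a'} .
\]
Embed $N^\circ=\Spec B\times\A^{a'}$ as a closed subscheme of $\PP^s\times\A^{a+a'}$, using $[1:b_1:\dots:b_s]$ for the first factor. Let $\ol N$ be its closure in $\PP^s\times\PP^{a+a'}$, which we view in a projective space by the Segre embedding.

The morphism $u$ sends $X_h$ into $N^\circ$. Since $X$ is reduced and $X_h$ is dense, $u$ factors through $\ol N$, and $u^{-1}(N^\circ)=X_h$. Put
\[
Z_N=Z_B\times\A^{a'},\qquad N=\ol N\setminus(\ol Z_N\setminus Z_N),\qquad Z_\infty=Z\setminus X_h .
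\]
Then $Z_N$ is closed in $N$ and lies in the smooth open subset $N^\circ$. The coordinates on $\PP^s$ with indices $1,\dots,s'$ vanish on $Z_N$, hence on $\ol Z_N$. Therefore $u^{-1}(\ol Z_N)\subset Z$. Moreover $u^{-1}(Z_N)=Z\cap X_h$. This proves (1), and it shows that $u(X\setminus Z_\infty)\subset N$.

By (E1), the pullback of $\beta_B$ to $N^\circ$ extends to a class $\beta\in E^{Z_N}_m(N)$. The classes $u^*\beta$ and $\alpha$ on $X\setminus Z_\infty$ agree on $X_h$, which contains their support. By (E1) they are equal.
\end{proof}

\subsection{Extension of the moving lemma}\label{sec noeth proof}

\begin{proposition}\label{move noeth}
In the situation of Theorem \ref{main noeth}, let $A\subset X$ be closed of codimension $\geq c$, and let $\alpha\in E^A_m(X)$. There is an improvement $(A',W)$ of $A$ such that the image of $\alpha$ in $E^W_m(X\setminus A')$ is zero.
\end{proposition}

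\begin{proof}
Apply Lemma \ref{model} to $A$, $P(A)$ and $\alpha$, obtaining $A_N\subset N\subset\ol N$, $\beta$, $u$ and $A_\infty$. Then apply Proposition \ref{move} to $A_N$, the finite set $u(P(A))$, and the morphism $u\circ g:T\to\ol N$. Call the resulting closed sets $A'_N$ and $W_N$, and put
\[
A'=u^{-1}(A'_N)\cup A_\infty,\qquad W=u^{-1}(W_N)\cup A .
\]
Since $u^{-1}(\ol A_N)\subset A$, the morphism $u$ sends $A'\setminus A$ into $A'_N\setminus\ol A_N$ and $W\setminus A$ into $W_N\setminus\ol A_N$. Also $A'$ misses $P(A)$. So $(A',W)$ is an improvement.

The morphism $u$ sends $X\setminus A'$ into $N\setminus A'_N$, and on $X\setminus A'$ the set $W$ is the preimage of $W_N$. By Lemma \ref{model}(2), the image of $\alpha$ in $E^W_m(X\setminus A')$ is the pullback of the image of $\beta$ in $E^{W_N}_m(N\setminus A'_N)$. The latter is zero by Proposition \ref{move}(3).
\end{proof}

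\begin{proof}[Proof of Theorem \ref{main noeth}]
Start with $Z_0=Z$ and $\alpha_0=\alpha$. Given $Z_j\in\mathcal S_j$ with $j<c$ and $\alpha_j\in E^{Z_j}_m(X)$, Proposition \ref{move noeth} and \eqref{triple} give an improvement $(Z_{j+1},W_{j+1})$ and a class $\alpha_{j+1}\in E^{Z_{j+1}}_m(X)$ that agrees with $\alpha_j$ in $E^{W_{j+1}}_m(X)$. By Lemma \ref{descend}, $Z_{j+1}\in\mathcal S_{j+1}$. The same lemma shows that $Z'=Z_c$, $\alpha'=\alpha_c$ and $W=W_1\cup\dots\cup W_c$ have the required properties.
\end{proof}

\section{Consequences for particular theories}

\subsection{Cycles}

\begin{corollary}\label{chow}
Let $X$ be a regular noetherian scheme over a field, with an ample line bundle, and let $S_1,\dots,S_r\subset X$ be integral closed subschemes. Every cycle of codimension $c$ on $X$ is rationally equivalent to a cycle whose support meets each $S_i$ in codimension $\geq c$ in $S_i$.
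\end{corollary}

\begin{proof}
Let the cycle be $z=\sum n_i[Z_i]$, with support $Z$; we may assume $c\geq1$. Take $k$ to be the prime field and $E=K$. As $X$ is regular, $K^Z(X)$ is the $K$-theory of coherent sheaves supported on $Z$. Apply Theorem \ref{main noeth} to $\alpha=\sum n_i[\OO_{Z_i}]$ and $T=\coprod S_i$. Let $z'$ be the codimension $c$ cycle of the resulting class $\alpha'$. It is supported on $Z'$, so it has the required position.

Let $\mathcal M^j$ be the category of coherent sheaves with support of codimension $\geq j$. Quillen's localization sequence contains
\[
\bigoplus_{\delta(x)=c-1}\kappa(x)^\times\xrightarrow{\ \partial\ }K_0(\mathcal M^c)\to K_0(\mathcal M^{c-1}),
\]
and $\partial$ followed by the cycle map is the divisor map \cite[\S7, 5.14--5.16]{Quillen}. The class $\alpha-\alpha'$ vanishes in $K_0(\mathcal M^{c-1})$. Hence $z-z'$ is a sum of divisors of rational functions.
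\end{proof}

Now let $k$ be perfect, and let $M$ be a strictly $\A^1$-invariant Nisnevich sheaf of abelian groups on $\Sm$. If $k$ is finite, assume that $M$ is a term of a homotopy module. Then $R\Gamma(-,M)$ is a cohomology theory. The Rost--Schmid complex $C^*(X,M)$ has in degree $c$ a direct sum over the points of codimension $c$, and its subcomplex of chains supported on a closed subset $Z$ computes $H^*_Z(X,M)$ \cite[Ch.~5]{Morel}.

Write $|a|$ for the closure of the support of a chain $a$. Given $g:T\to X$, let $C^c_g(X,M)$ consist of the chains $a\in C^c(X,M)$ such that $g^{-1}|a|$ has codimension $\geq c$ and $g^{-1}|da|$ has codimension $\geq c+1$.

\begin{corollary}\label{RS}
If $X$ is smooth and quasi-projective and $T$ is noetherian, the inclusion $C^*_g(X,M)\subset C^*(X,M)$ is a quasi-isomorphism.
\end{corollary}

\begin{proof}
For $Z$ of codimension $\geq c$, the group $H^c_Z(X,M)$ consists of the cocycles of degree $c$ supported on $Z$. So surjectivity on cohomology follows from Theorem \ref{main smooth}; in degree $0$ there is nothing to prove.

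For injectivity, let $a\in C^{c+1}_g(X,M)$ with $a=db$. Then $b$ is a cocycle on $X'=X\setminus|a|$. By surjectivity for $X'$, we can write $b=b'+de$ on $X'$, with $b'$ in good position there. The schemes $X$ and $X'$ have the same points of codimension $\leq c$. So the equation holds on $X$, and $db'=a$. The support of $b'$ in $X$ is contained in the union of $|a|$ and its support in $X'$. Therefore $b'\in C^c_g(X,M)$.
\end{proof}

\begin{remark}
For $M=\mathbf K^{MW}_c$ this is a moving lemma for Chow--Witt groups. In characteristic $\neq2$ it also holds for the groups twisted by a line bundle $\mathcal L$. To see this, embed $X$ by a very ample bundle of the form $\mathcal L\otimes\mathcal A^{2}$. The open set $U$ in Step 4 of Proposition \ref{move} misses a hyperplane section, so $\mathcal L|_U$ is a square and the twist disappears on $U$. Outside $U$ the proof uses only excision for open immersions and (E3). The latter holds for the twisted groups because the trace form of an extension of odd degree $d$ of finite fields is $d\langle1\rangle$.
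\end{remark}

\subsection{Effacement}

Let $X$ be smooth and quasi-projective over an arbitrary field. Let $S\subset X$ be a closed subset of dimension $s$, or a finite set of points, in which case we put $s=0$. Write $E^Z_m(X_S)$ for the colimit of the groups $E^Z_m(U)$ over the open neighborhoods $U$ of $S$, and use similar notation for $X_S\setminus Z$.

\begin{corollary}\label{efface}
Let $Z\subset X$ be closed of codimension $\geq c>s$. There is a closed subset $W\supset Z$ of codimension $\geq c-1$ such that, for every cohomology theory $E$:
\begin{enumerate}
\item the map $E^Z_*(X)\to E^W_*(X_S)$ is zero;
\item if $c>s+1$, the map $E^Z_*(X_S)\to E^W_*(X_S)$ is zero.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $T=S$, or the disjoint union of its points if $S$ is finite. Use the sets $Z_j$, $W_j$ and $W$ from the proof of Theorem \ref{main smooth}. Then $Z_c$ misses $S$, which gives (1).

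For (2), let $X_0$ be a neighborhood of $S$. Proposition \ref{move}(4) gives open sets $X_0\supset X_1\supset\dots\supset X_c$ such that each map $E^{Z_j}_*(X_j)\to E^{W_{j+1}}_*(X_{j+1}\setminus Z_{j+1})$ is zero. They all contain $S$, because $s<c-1$. By \eqref{triple}, the image of $E^Z_*(X_0)$ in $E^W_*(X_c)$ comes from $E^{Z_c}_*(X_c)$. It therefore vanishes on the neighborhood $X_c\setminus Z_c$ of $S$.
\end{proof}

Let $E_m(X_S^{\leq j})$ denote the colimit of the groups $E_m(X_S\setminus Z)$ over all closed $Z$ of codimension $>j$.

\begin{corollary}\label{finite level}
\begin{enumerate}
\item For $j\geq s$, the map $E_m(X_S)\to E_m(X_S^{\leq j})$ is injective, and its image equals the image of $E_m(X_S^{\leq j+1})$.
\item Let $S$ be finite, and let $X=Z^0\supset Z^1\supset Z^2\supset\cdots$ be closed subsets with $Z^c$ of codimension $\geq c$. They can be enlarged, subject to the same conditions, so that for all $E$ and $m$ the following complex is exact:
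\[
0\to E_m(X_S)\to E^{Z^0}_m(X_S\setminus Z^1)\to E^{Z^1}_{m-1}(X_S\setminus Z^2)\to\cdots .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E^{(c)}_*(X_S)$ be the colimit of the groups $E^Z_*(X_S)$ over all $Z$ of codimension $\geq c$. Applying Corollary \ref{efface}(1) to each neighborhood of $S$ shows that $E^{(c)}_*(X_S)\to E^{(c-1)}_*(X_S)$ is zero for $c>s$. Assertion (1) follows from the cases $c=j+1$ and $c=j+2$, together with \eqref{triple}.

For (2), work downward from the largest $c$ with $Z^c\neq\emptyset$. For $c\geq2$, enlarge $Z^{c-1}$, and with it the larger members of the chain, by the set $W$ that Corollary \ref{efface}(2) provides for $Z^c$. Then all the maps $E^{Z^c}_*(X_S)\to E^{Z^{c-1}}_*(X_S)$ vanish; the case $c=1$ is covered by the first paragraph. So the sequences \eqref{triple} break into short exact sequences, and these splice to give the complex.
\end{proof}

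\begin{corollary}\label{gersten}
Let $E$ be a continuous cohomology theory over a perfect field $k$, and let $X$ be the spectrum of a regular semilocal $k$-algebra. Write $X_x=\Spec\OO_{X,x}$. Then the following complex is exact:
\[
0\to E_m(X)\to\bigoplus_{\delta(x)=0}E_m(X_x)\to\bigoplus_{\delta(x)=1}E^x_{m-1}(X_x)\to\bigoplus_{\delta(x)=2}E^x_{m-2}(X_x)\to\cdots .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{main noeth} with $T$ the set of closed points. The set $Z'$ contains no closed point, so it is empty. Hence, in the notation above, $E^{(c)}_*(X)\to E^{(c-1)}_*(X)$ is zero for all $c\geq1$. By (E1) and continuity, the cofiber of $E^{(c+1)}(X)\to E^{(c)}(X)$ has homotopy groups $\bigoplus_{\delta(x)=c}E^x_*(X_x)$. Splicing the resulting short exact sequences gives the complex.
\end{proof}

For $K$-theory this is Panin's theorem \cite{Panin}. The proof above needs no purity statement for $E$.

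\begin{remark}\label{limits}
The ample line bundle cannot be dropped. Hironaka's smooth complete threefold contains irreducible curves $C_1,C_2$ with $C_1+C_2$ numerically trivial \cite[App.~B, 3.4.1]{Hartshorne}. Choose points $x_i\in C_i$. A prime divisor missing both points has nonnegative degree on each curve, hence degree zero on each. So a divisor of positive degree on $C_1$ cannot be moved off $\{x_1,x_2\}$.

We do not know whether (E3) can be dropped. Nor does the method reach mixed characteristic, since both Lemma \ref{specialize} and Lemma \ref{model} use the ground field. An extension of Theorem \ref{main noeth} to that setting would contain Gersten's conjecture for the $K$-theory of an arbitrary discrete valuation ring.
\end{remark}

\end{document}
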